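\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\MnD}{\mathcal{M}(n,D)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\renewcommand{\labelenumi}{\roman{enumi})}

\title[The singular set of a collapse]{A lower bound for the singular set of a collapse under bounded curvature and diameter}
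\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of closed $n$-manifolds with bounded sectional curvature and diameter which collapse to a space $Y$ of codimension $k\geq 1$. We show that if the manifolds are not null-cobordant, then $Y$ has singular points, and its singular set has dimension at least $\frac n3-c(k)$. If the collapsing fibers are flat, the bound improves to $\frac{2n}{5}-k$, and the factor $\frac25$ is optimal for every $k$. In particular, a manifold of bounded curvature which is close enough to a Riemannian manifold of lower dimension is a boundary.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\MnD$ the class of closed connected Riemannian $n$-manifolds with $|\sec|\leq 1$ and diameter at most $D$. Suppose that a sequence $(M_i)$ in $\MnD$ has a Gromov--Hausdorff limit $Y$ of dimension $n-k<n$. By work of Gromov \cite{Gro}, Fukaya \cite{Fuk} and Cheeger--Fukaya--Gromov \cite{CFG}, the manifolds $M_i$ are eventually singular fibrations over $Y$ with infranil fibers. The \emph{singular set} $\Sing(Y)$ consists of the points whose tangent cone is not Euclidean.

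One would like to read off properties of $Y$ from the manifolds $M_i$. Roos \cite{Roo} showed that the quotient of volume and injectivity radius detects whether $k\leq1$, in which case $Y$ is an orbifold. Here we ask how singular $Y$ is forced to be by the topology of the $M_i$. The Euler characteristic and the Pontryagin numbers give no information, since they vanish as soon as the volume is small. Stiefel--Whitney numbers can survive a collapse. Our main result says that they do so only if the limit has a large singular set.

We say that a closed manifold \emph{bounds} if it is the boundary of a compact manifold. The collapse has \emph{flat fibers} if the nilmanifolds in Theorem \ref{structure} below are tori. This is automatic for $k\leq 2$.

\begin{thm}\label{main}
Let $(M_i)_{i\in\mathbb N}$ be a sequence in $\MnD$ converging to a space $Y$ of dimension $n-k$, where $k\geq1$. If none of the $M_i$ bounds, then
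\begin{enumerate}
\item $\Sing(Y)\neq\emptyset$,
\item $\dim\Sing(Y)\geq \frac n3-c(k)$, where $c(k)$ depends only on $k$,
\item $\dim\Sing(Y)\geq \frac{2n}5-k$ if the collapse has flat fibers.
\end{enumerate}
\end{thm}

For every $k$ and infinitely many $n$ there are such sequences with flat fibers and $\dim\Sing(Y)\leq\frac{2n}5+2k$, see Example \ref{sharp}. So the factor $\frac25$ in iii) is optimal, and the best factor in ii) lies between $\frac13$ and $\frac25$. We do not know its value.

\begin{cor}\label{smooth}
For every closed Riemannian manifold $Y$ and every $n>\dim Y$ there is an $\eps>0$ such that every closed connected $n$-manifold $M$ with $|\sec|\leq1$ and $d_{\mathrm{GH}}(M,Y)<\eps$ bounds. If $M$ is oriented, it bounds an oriented manifold.
\end{cor}

Earlier work concerns the case where $Y$ is a point. There, part i) is the statement that almost flat manifolds bound, which was conjectured by Farrell--Zdravkovska \cite{FZ} and Yau \cite{Yau}. Hamrick and Royster \cite{HR} proved it for flat manifolds. Farrell and Zdravkovska treated holonomy groups of order two and those acting faithfully on the center. Davis and Fang \cite{DF} treated cyclic and quaternionic Sylow $2$-subgroups, and further cases are due to Han, Huang and Zhang \cite{HHZ}. Our subject is the case of limits of positive dimension, and above all singular ones.

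The model for Theorem \ref{main} is Boardman's five halves theorem \cite{Boa}: an involution on a closed $n$-manifold which does not bound has a fixed set of dimension at least $\frac{2n}5$. In codimension one, the rotation of the circle fibers by $\pi$ is an involution whose fixed points lie over $\Sing(Y)$. So for $k=1$ the theorem follows directly from Boardman's.

\begin{ex}\label{dold}
Let $M^5$ be the mapping torus of complex conjugation on $\mathbb{CP}^2$. This Dold manifold has $w_2w_3\neq0$. When the circle shrinks, $M$ collapses with bounded curvature to the orbifold $\mathbb{CP}^2/\Z_2$, whose singular set is $\mathbb{RP}^2$. This orbifold is homeomorphic to $S^4$. Hence it is not enough in Corollary \ref{smooth} that $Y$ is a topological manifold.
\end{ex}

\begin{ex}
Let $Z$ be the flat $3$-manifold obtained as the mapping torus of $-\mathrm{id}$ on $T^2$. In the circle action on $Z$, the rotation by $\pi$ fixes four circles. If $Z$ is the generic fiber of a collapse, the corresponding involution has fixed points over every point of $Y$, and Boardman's theorem says nothing.
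\end{ex}

Thus the main task is to remove the fixed components which lie over all of $Y$. We show by induction that they bound, together with their normal bundles. For flat fibers we use translations of order two, as in \cite{HR}. For nilpotent fibers there need not be enough translations. We therefore embed a given fixed set in a new manifold, on which it is fixed by a reflection. To conclude that it bounds, we need a counterpart of Boardman's theorem in which one large fixed component is allowed. Its simplest form is the following.

\begin{prop}\label{intro}
Let $\theta$ be an involution on a closed manifold $P$ and let $V$ be an equivariant vector bundle of rank $v\geq1$. Let $F$ be a fixed component with normal bundle isomorphic to $V|_F$, over which $\theta$ acts trivially on $V$. Suppose that all other fixed components have dimension at most $s$, and that over none of them $\theta$ acts on $V$ by $-\mathrm{id}$. If $\dim F>3s+v^2$, then $F$ bounds.
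\end{prop}

Section 2 extracts from collapsing theory the topological structure that we need. Section 3 contains the two results on involutions, including Proposition \ref{intro}. In Section 4 we carry out the induction, prove Theorem \ref{main} and construct the examples.

\section{Collapsing sequences and nil bundles}

We use the structure theory in the following form, see \cite{Fuk}, \cite{CFG} and the accounts in \cite{CR}, \cite{Ron}.

\begin{thm}[Fukaya, Cheeger--Fukaya--Gromov]\label{structure}
Let $(M_i)$ be a sequence in $\MnD$ which collapses to $Y$. After passing to a subsequence and to nearby invariant metrics, there are a closed $O(n)$-manifold $\tilde Y$ and equivariant fiber bundles $FM_i\to\tilde Y$, defined on the orthonormal frame bundles, with the following properties.
\begin{enumerate}
\item $Y$ is homeomorphic to $\tilde Y/O(n)$, and $\Sing(Y)$ corresponds to the non-principal orbits.
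\item The fibers are nilmanifolds. Their canonical flat connections vary smoothly and are preserved by $O(n)$.
\item The local right invariant vector fields along the fibers are the lifts of local Killing fields of $M_i$. In particular, they preserve the solder form.
\end{enumerate}
\end{thm}

Of iii) we only use the invariance of the solder form, which is achieved by the same averaging as the invariance of the metric. For standard facts on compact transformation groups and on lattices in nilpotent groups we refer to \cite{Bre} and \cite[Chapter II]{Rag}.

\begin{defi}
Let $K$ be a compact Lie group and $B$ a closed $K$-manifold with $B/K$ connected. Let $\fl\to B$ be a smooth $K$-equivariant bundle of nilpotent Lie algebras of dimension $k\geq1$, and let $L_b$ be the simply connected group of $\fl_b$. A \emph{nil bundle} of rank $k$ is a $K$-equivariant fiber bundle $X\to B$, with $X$ closed, together with a smooth $K$-equivariant fiberwise action of $L$ such that
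\begin{enumerate}
\item $L_b$ acts transitively on $X_b$, with discrete stabilizers $N_x$,
\item $K$ acts freely on $X$,
\item $K_b$ acts faithfully on $\fl_b$ if $b$ is \emph{principal}, i.e.\ lies in a principal orbit.
\end{enumerate}
We put $\beta=\dim B/K$. We write $\sigma$ for the dimension of the set of non-principal orbits in $B/K$, with $\sigma=-\infty$ if this set is empty.
\end{defi}

Let $H_b$ be $H_1(X_b;\Z)$ modulo torsion, and let $K_b^0$ be the identity component of $K_b$.

\begin{lem}\label{holonomy}
Let $X\to B$ be a nil bundle.
\begin{enumerate}
\item $K_b^0$ acts trivially on $\fl_b$. The vector field on $X_b$ generated by an element of the Lie algebra $\fk_b$ is also generated by an element of $\fl_b$.
\item If $b$ is principal, then $K_b$ is finite and acts faithfully on $H_b/4H_b$. In particular, its order is bounded in terms of $k$.
\item There is a $K$-invariant bundle of finite groups $G\subset\Aut(\fl)$ over $B$ such that $G_b$ is the image of $K_b$ for all principal $b$.
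\end{enumerate}
\end{lem}

\begin{proof}
We have $H_b\otimes\R=\fl_b/[\fl_b,\fl_b]$, and a compact group of automorphisms of $\fl_b$ acts faithfully on this quotient. This gives the first claim of i). Together with Minkowski's lemma it gives ii). The vector field of an element of $\fk_b$ is therefore $L_b$-invariant. It is given by a function $f\colon X_b\to\fl_b$ with $f(\ell x)=\mathrm{Ad}_\ell f(x)$. Bounded orbits of unipotent groups are points, so $f$ is constant.

For iii), let $S$ be a linear slice at $b$, and identify $\fl|_S$ with $S\times\fl_b$ as a $K_b$-vector bundle. The finite group $Q=K_b/K_b^0$ acts on the principal part of $S/K_b^0$, which is a connected manifold. Its generic stabilizer is thus the kernel $Q_0$ of this action. Hence the image of $K_c$ in $Q$ equals $Q_0$ for all principal $c\in S$. By i), the image of $K_c$ in $GL(\fl_b)$ does not depend on $c$. So these images extend to a bundle of groups over $B$.
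\end{proof}

\begin{lem}\label{frames}
The bundles $FM_i\to\tilde Y$ are nil bundles with $K=O(n)$, of rank $n-\dim Y$, and $\sigma=\dim\Sing(Y)$.
\end{lem}

\begin{proof}
Let $\fl_b$ be the Lie algebra of parallel vector fields on the fiber over $b$. Only faithfulness needs proof. By Theorem \ref{structure} iii), the solder form defines a linear map $\fl_b\to\R^n$ which is independent of the point in the fiber. This map is $K_b$-equivariant, and its cokernel is the slice representation at $b$. For principal $b$ the latter is trivial. So an element of $K_b\subset O(n)$ acting trivially on $\fl_b$ acts trivially on $\R^n$. As principal stabilizers are finite, the rank is $n-\dim Y$.
\end{proof}

Let $\Omega$ be the set of $K$-invariant sections $s$ of $G$ with $s^2=1$. By invariance they are central in $G$. Hence $\Omega$ is an elementary abelian $2$-group, which embeds in every $G_b$. We call $\iota=[G_b:\Omega]$ the \emph{index} of the nil bundle.

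A \emph{base change} is a map $B'\to B$ of closed $K$-manifolds, with $B'/K$ connected, which is finite-to-one on orbit spaces and is a surjective covering over the principal part of $B$. The preimage of this part is dense in $B'$ and has locally constant orbit type, so it consists of principal points. Therefore the pullback of $X$ is a nil bundle with $\beta'=\beta$, $\sigma'\leq\sigma$ and $G'\subset G$. Since $\Omega'\supset\Omega\cap G'$, we have
\begin{equation}\label{index}
\iota'\leq\iota,\qquad\text{and}\qquad \iota'<\iota\ \text{ if }\ \Omega'\not\subset\Omega .
\end{equation}

Finite $K$-equivariant coverings of $B$ correspond to finite sets with an action of $\pi_1(EK\times_KB)$, which we call the monodromy. Passing to a Sylow subgroup, we can make the monodromy group of any such covering a $2$-group by a base change which is a covering of odd degree.

\section{Involutions with small fixed components}

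Cohomology has coefficients in $\F$. Let $U_1,\dots,U_p$ be real vector bundles over a closed manifold $F$. The \emph{characteristic numbers} of $(F;U_1,\dots,U_p)$ are the numbers $\langle f\cdot g,[F]\rangle$, where $f$ is a homogeneous polynomial in the Stiefel--Whitney classes of $TF$ and $g$ is one in those of the $U_j$. We call $\deg f$ the \emph{tangential degree}. We say that $(F;U_1,\dots,U_p)$ \emph{bounds} if all these numbers vanish. They do not change under coverings of odd degree.

For a partition $\omega$, let $s_\omega$ be the monomial symmetric function in the formal roots of a bundle. Call $\omega$ \emph{non-dyadic} if no part has the form $2^j-1$.

\begin{lem}\label{numbers}
Suppose that $(F;U_1,\dots,U_p)$ does not bound, and let $a$ be the least tangential degree of a nonzero characteristic number. Then $\langle s_\omega(TF)\,g,[F]\rangle\neq0$ for some $g$ and some non-dyadic partition $\omega$ of $a$.
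\end{lem}

\begin{proof}
The unoriented bordism of $\prod BO(\rk U_j)$ is a free module over the bordism ring, on manifolds $Z_\alpha$ which represent a basis of homology \cite[\S17]{CF}. Write our class as $\sum[P_\alpha][Z_\alpha]$, omitting the terms with $[P_\alpha]=0$, and let $a_0=\min\dim P_\alpha$. Numbers of tangential degree less than $a_0$ vanish, because then $\deg g>\dim Z_\alpha$. In tangential degree $a_0$ they equal $\sum_{\dim P_\alpha=a_0}f[P_\alpha]\,g[Z_\alpha]$. The claim follows, since the non-dyadic numbers $s_\omega$ detect unoriented bordism classes \cite[Chapter VI]{Sto}.
\end{proof}

Now let $\theta$ be an involution on a closed manifold $P$, and write $H^*(B\Z_2)=\F[t]$. For an equivariant class $\Psi$ of degree at most $\dim P$, with underlying ordinary class $\Psi_0$, the localization formula reads
\begin{equation}\label{localization}
\langle\Psi_0,[P]\rangle=\sum_Z\Big\langle\frac{\Psi|_Z}{e(\nu_Z)},[Z]\Big\rangle ,
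\end{equation}
see \cite{KS}. Here $Z$ runs over the fixed components, and $e(\nu_Z)=\prod(t+y)$, the product being taken over the roots $y$ of the normal bundle.

We use the device by which Kosniowski and Stong \cite{KS} prove Boardman's theorem. Let $\tilde s_\omega$ be obtained from $s_\omega$ by replacing each power $x^{2j+\delta}$ of a root, $\delta\in\{0,1\}$, by $(x(x+t))^jx^\delta$. For an equivariant bundle this is an equivariant class with underlying class $s_\omega$. On a fixed component $Z$ each root has the form $y$ or $y+t$, with $y$ a root of an eigenbundle. Hence
\begin{equation}\label{order}
\tilde s_\omega|_Z\in H^{\geq o(\omega)}(Z)[t],\qquad o(\omega)=\sum_j\lfloor\omega_j/2\rfloor .
\end{equation}
If $\omega$ is non-dyadic, it has no part $1$ or $3$, so $o(\omega)\geq\frac25|\omega|$.

Fix finitely many equivariant bundles on $P$. We call a union $Z$ of fixed components \emph{negligible} if it is a disjoint union of manifolds each of which bounds together with its normal bundle and the $(\pm1)$-eigenbundles of the given bundles. Such a $Z$ contributes zero to \eqref{localization} whenever $\Psi$ is a polynomial in $t$ and the equivariant Stiefel--Whitney classes of $TP$ and the given bundles.

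\begin{prop}\label{boardman}
Let $U_1,\dots,U_p$ be equivariant bundles on $P$ of total rank $\rho$. Suppose that the fixed set is the disjoint union of a negligible part and a part $S$ of dimension at most $s$. If $S=\emptyset$ or $\dim P-\rho>\frac52s$, then $(P;U_1,\dots,U_p)$ bounds.
\end{prop}

\begin{proof}
Consider $\Psi=\tilde s_\omega(TP)\prod_j\tilde s_{\omega^j}(U_j)$, of degree $\dim P$, where $\omega$ is non-dyadic and $\omega^j$ has at most $\rk U_j$ parts. Then
\[
o(\omega)+\sum_jo(\omega^j)\geq\tfrac25|\omega|+\tfrac12\max\Big\{0,\sum_j|\omega^j|-\rho\Big\}\geq\tfrac25(\dim P-\rho).
\]
So $\Psi$ vanishes on $S$ by \eqref{order}. Now apply \eqref{localization} and Lemma \ref{numbers}.
\end{proof}

The next result contains Proposition \ref{intro}. When $S$ is empty, it is a degree argument of the kind used in \cite{DF}.

\begin{prop}\label{reflection}
Let $V,U_1,\dots,U_p$ be equivariant bundles on $P$ of total rank $\rho$, with $v=\rk V\geq1$. Suppose that the fixed set is the disjoint union of a negligible part and parts $F$ and $S$ such that
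\begin{enumerate}
\item $\theta$ acts trivially on $V$ and the $U_j$ over $F$, and $\nu_F\cong V|_F$,
\item $\dim S\leq s$, and over no point of $S$ does $\theta$ act on $V$ by $-\mathrm{id}$.
\end{enumerate}
If $S=\emptyset$ or $\dim F>3s+\rho^2$, then $(F;V,U_1,\dots,U_p)$ bounds.
\end{prop}

\begin{proof}
Assume the contrary, and choose $a$ and $\omega$ by Lemma \ref{numbers}. Let $\hat P\to P$ be the fiber product of the bundles of complete flags in $V,U_1,\dots,U_p$. Its fibers have dimension $h\leq\frac12\rho(\rho-1)$. Let $x_1,\dots,x_\rho$ be the equivariant first Stiefel--Whitney classes of the tautological line bundles, where $x_1,\dots,x_v$ belong to $V$. We also regard them as the variables of $R=\F[x_1,\dots,x_\rho]$. Fiber integration maps $R$ onto the polynomials in the Stiefel--Whitney classes of the given bundles. Hence, if $\hat F$ is the preimage of $F$,
\[
u(g)=\langle s_\omega(TF)\,g,[\hat F]\rangle
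\]
is a nonzero functional on the homogeneous polynomials of degree $N=\dim F+h-a$.

For $1\leq i\leq v$ and $\Phi\in R[t]$ homogeneous of degree $N$, we apply \eqref{localization} on $\hat P$ to
\[
\tilde s_\omega(TP)\cdot\Phi\cdot\prod_{l\leq v,\ l\neq i}(x_l+t).
\]
This class has degree $\dim\hat P-1$, so the local contributions add up to zero. Those over the negligible part cancel, as one sees by first integrating over the fibers. The contribution of $\hat F$ is $\langle\tilde s_\omega(TP)\Phi/(t+x_i),[\hat F]\rangle$. On $F$, the class $\tilde s_\omega(TP)$ equals $s_\omega(TF)$ plus terms of tangential degree less than $a$, and these do not contribute. Expanding $1/(t+x_i)$ in powers of $x_i$, we find that $\hat F$ contributes $t^{-1}u(\Phi|_{t=x_i})$. Setting $t=1$ gives
\begin{equation}\label{relation}
u(\Phi|_{t=x_i})=\lambda_i(\Phi|_{t=1}),
\end{equation}
where the linear map $\lambda_i\colon R\to\F$ is the sum of the contributions over $S$. If $S=\emptyset$, this is already a contradiction.

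On each fixed component $Z$ over $S$ we have $x_l-\eps_lt\in H^1(Z)$ for some $\eps\in\F^\rho$. Accordingly $\lambda_i=\sum_\eps\lambda_i^\eps$. By ii),
\begin{equation}\label{missing}
\lambda_i^\eps=0\quad\text{if }\eps_1=\dots=\eps_v=1.
\end{equation}
Let $\fm_\eps\subset R$ be the maximal ideal of $\eps$, and put $r=\lfloor s+h-\frac25a\rfloor$. By \eqref{order}, $\lambda_i^\eps$ vanishes on $\fm_\eps^{r+1}$, and it vanishes identically if $r<0$. So we may assume $r\geq0$. Our hypothesis gives
\[
N\geq3r+\rho+1.
\]
The ring $R/(x_1^2+x_1,\dots,x_\rho^2+x_\rho)^{r+1}=\prod_\eps R/\fm_\eps^{r+1}$ is spanned by polynomials of degree at most $2r+\rho$. This yields the following principle, which also holds for fewer variables.

\smallskip
$(*)$ If functionals $\mu^\eps$ vanish on $\fm_\eps^{r+1}$, and their sum vanishes on all polynomials of degree at most $2r+\rho$, then every $\mu^\eps$ is zero.
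\smallskip

First take $\Phi$ divisible by $x_i+t$ in \eqref{relation}. We get $\lambda_i((x_i+1)f)=0$ for $\deg f\leq N-1$. By $(*)$, each $\lambda_i^\eps$ vanishes on the ideal $(x_i+1)$. In particular, $\lambda_i^\eps=0$ if $\eps_i=0$.

Next let $2\leq l\leq v$. For a polynomial $f(x_2,\dots,x_\rho)$ put $f^*=x_1^Nf(x_2/x_1,\dots,x_\rho/x_1)$. If $\eps_1=1$, then $x_1$ is invertible modulo $\fm_\eps^{r+1}$, and we can define
\[
\mu^\eps(f)=(\lambda_1^\eps+\lambda_l^\eps)(f^*).
\]
This functional vanishes on the $(r+1)$-st power of the maximal ideal of $(\eps_2,\dots,\eps_\rho)$. If $\deg f\leq 2r+\rho$, then $f^*$ is a homogeneous polynomial of degree $N$ divisible by $x_1^{r+1}$. So the points with $\eps_1=0$ do not contribute, and \eqref{relation} gives
\[
\sum_{\eps_1=1}\mu^\eps(f)=\lambda_1(f^*)+\lambda_l(f^*)=u(f^*)+u(f^*)=0.
\]
By $(*)$, all $\mu^\eps$ vanish. If $\eps_1=1$ and $\eps_l=0$, then $\lambda_l^\eps=0$, so $\lambda_1^\eps(f)=\lambda_1^\eps(f^*)=0$ for all $f$. As $\lambda_1^\eps$ also vanishes on $(x_1+1)$, it is zero.

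We have shown that $\lambda_1^\eps=0$ unless $\eps_1=\dots=\eps_v=1$. By \eqref{missing}, $\lambda_1=0$. Hence $u=0$, a contradiction.
\end{proof}

\section{The dimension of the singular set}

An \emph{automorphism} of a nil bundle is a pair of $K$-equivariant automorphisms of $X$ and $\fl$ which cover the identity of $B$ and are compatible with the action of $L$. Let $E$ be an elementary abelian $2$-group acting by automorphisms. Then $X^E\to B$ is a proper submersion, so $X^E$ is either empty or meets every fiber. The quotient $F=X^E/K$ is a closed manifold of dimension $\beta+m$, where $m=\rk\fl^E$. A $K$-vector bundle on $B$ induces a vector bundle on $F$. We call such bundles \emph{basic}.

Theorem \ref{main} will be the case $E=1$, $\rho=0$ of the next proposition.

\begin{prop}\label{induction}
Let $X$ be a nil bundle of rank at most $k$, let $F=X^E/K$ be as above, and let $U_1,\dots,U_p$ be basic bundles of total rank $\rho$. Then $(F;U_1,\dots,U_p)$ bounds in each of the following cases:
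\begin{enumerate}
\item $\sigma=-\infty$,
\item $\beta>3\sigma+c$, for a suitable constant $c=c(k,\rho)$,
\item $\fl$ is abelian and $\beta+m-\rho>\frac52(\sigma+m)$.
\end{enumerate}
\end{prop}

We need three lemmas. The first describes the fixed set of a further automorphism $\tau$ with $\tau^2=1$ which commutes with $E$. Since $\tau$ covers the identity of $B$, it acts on $F$ and on all basic bundles. A point $x\in X_b^E$ represents a fixed point in $F$ exactly if $\tau dx=x$ for some $d\in K$. This $d$ is unique, lies in $K_b$ and satisfies $d^2=1$. At this fixed point, $\tau$ acts on basic bundles as $d$ does.

\begin{lem}\label{fixed}
The fixed set of $\tau$ in $F$ is the disjoint union of a part of dimension at most $\sigma+m$ and finitely many \emph{generic pieces}
\[
F'=(X')^{E\times\langle\tau d\rangle}/K .
\]
Here $X'$ is the pullback of $X$ under a base change $B'\to B$, and $d\colon B'\to K$ is an equivariant map with $d(b')\in K_{b'}$ and $d^2=1$. The normal bundle of $F'$ and the eigenbundles of $\tau$ in basic bundles are basic for $X'$.
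\end{lem}

We call the element of $\Omega'$ induced by $d$ the \emph{type} of $F'$.

\begin{proof}
The set $I=\{(b,d):d\in K_b,\ d^2=1\}$ is a closed $K$-manifold. Indeed, it is the union of the manifolds $K\times_{C_K(d)}B^d$ over finitely many conjugacy classes. The map $I/K\to B/K$ is finite-to-one, and $I\to B$ is a covering over the principal part. The fixed set of $\tau$ is $(X\times_BI)^{E\times\langle\tau d\rangle}/K$. The components of $I/K$ which meet the preimage of the principal part give the generic pieces. The rest of the fixed set lies over the non-principal orbits. Its dimension is at most $\sigma+m$, as the fibers of $F\to B/K$ have dimension at most $m$.

The claim on eigenbundles is clear. For the normal bundle it suffices to show that $TF$ is equivariantly induced by a $K\times\langle\tau\rangle$-bundle on $B$. An invariant connection on $X^E\to B$ identifies $T_xX^E$ with $\fl_b^E\oplus T_bB$. Then $TF$ is the cokernel of the infinitesimal action $\alpha_x\colon\fk\to\fl^E_b\oplus T_bB$. Let $\bar\alpha_b$ be the average of $\alpha_x$ over $X^E_b$, for the probability measure given by a volume element of $\fl_b^E$. The second component of $\alpha_x$ does not depend on $x$, and its kernel is $\fk_b$. On $\fk_b$ the first component does not depend on $x$ either, by Lemma \ref{holonomy} i). So all convex combinations of $\alpha_x$ and $\bar\alpha_b$ are injective. Hence $TF$ is induced by the cokernel of $\bar\alpha$.
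\end{proof}

The second lemma replaces $X$ by a simpler nil bundle with the same fixed set and more symmetry. Put $\fl_0=\fl^E$, and let $\Omega_0\subset\Omega$ be the subgroup acting trivially on $\fl_0$.

\begin{lem}\label{split}
Suppose that $X^E\neq\emptyset$, that $\fl_0\neq\fl$, and that the monodromy group of $H_b/4H_b$ is a $2$-group. Then there is a $K$-invariant bundle of subalgebras
\[
\fl^\sharp=\fl_0\oplus V_1\oplus\dots\oplus V_q\subset\fl,\qquad q\geq1,
\]
with nonzero $K$-invariant summands $V_j$, which has the following properties.
\begin{enumerate}
\item Distinct summands commute, and $[V_j,V_j]\subset\fl_0$. The group $\Omega$ acts on $V_j$ by a character $\chi_j$, and $G$ acts faithfully on $\fl^\sharp$.
\item Let $\theta_j$ be $-1$ on $V_j$ and $+1$ on the other summands, and let $\Theta=\langle\theta_1,\dots,\theta_q\rangle$. There are a finite $K$-covering $B^\sharp\to B$ and a bundle $X^\sharp\to B^\sharp$ which is a nil bundle for $\fl^\sharp$ over each component of $B^\sharp/K$. The group $\Theta$ acts on it by automorphisms, with fixed points in every fiber, and $(X^\sharp)^\Theta=X^E$ as $K$-manifolds over $B$.
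\end{enumerate}
\end{lem}

\begin{proof}
Choose a section $x$ of $X^E$ over a small ball in $B$. The lattices $N_{x(b)}$ form a trivial local system. By Malcev rigidity this trivializes $L$ and $X=L/N_x$ over the ball. In such a \emph{chart}, $\fl$ has a constant rational structure $\fl_\Q$, and $E$ acts by constant rational automorphisms. So $\fl_0$ and its centralizer $\fc$ are constant and rational.

We claim that each $s\in\Omega$ acts on $\fc$ by a constant rational map. At a principal point $b$ we regard $s$ as an element of $K_b$ and write $sx=\ell x$. As $sx$ is fixed by $E$, the map $e\mapsto\ell^{-1}e(\ell)$ is a cocycle with values in $N_x$. Induction over the central series shows that $H^1(E;\exp\fl_\Q)$ is trivial. Hence $\ell=\ell_0\ell_1$ with $\ell_0\in\exp\fl_0$ and $\ell_1\in\exp\fl_\Q$. Since $s(N_x)=N_{sx}=\ell N_x\ell^{-1}$, we get $s(\fl_\Q)=\mathrm{Ad}_{\ell_0}\fl_\Q$. Thus $s$ preserves $\fc\cap\fl_\Q$. A smooth family of matrices which is rational on an open dense set is constant, and the claim follows.

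Call a nonzero $K$-subbundle of $\fc$ \emph{admissible} if it is constant and rational in all charts and $E\times\Omega$ acts on it by a character. The joint eigenbundles in $\fc$ are admissible, and so is any nonzero bracket of two admissible bundles. For $1\neq s\in\Omega_0$, the $(-1)$-eigenspace of $s$ is a nonzero $\fl_0$-module, so it meets $\fc$ by Engel's theorem. Hence $\Omega_0$ acts faithfully on $\fc$.

Suppose that $\Omega_0\neq1$. Choose admissible $V_1,\dots,V_q$ whose characters restrict to a basis of the dual of $\Omega_0$, such that the sum of their depths in the lower central series of $\fl$ is maximal. If $[V_i,V_j]\neq0$ for some $i\neq j$, replacing $V_j$ by this bracket would increase the sum. So the $V_j$ commute with each other. The group $E$ acts nontrivially on each of them, because $\Omega_0$ does. If $\Omega_0=1$, let $q=1$ and let $V_1$ be any admissible bundle on which $E$ acts nontrivially. It exists by Engel's theorem. In both cases $[V_j,V_j]\subset\fl_0$, and $E$ acts on $\fl^\sharp$ through $\Theta$.

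By Lemma \ref{holonomy} ii) and our hypothesis, $G_b$ is a $2$-group on which the monodromy acts through a $2$-group. If the kernel of its action on $\fl^\sharp$ were nontrivial, it would contain an odd number of involutions, and one of them would be fixed by the monodromy. This would be a nontrivial element of $\Omega_0$ acting trivially on all $V_j$, which is impossible. This proves i).

For ii), let $L^\sharp=\exp\fl^\sharp$, and consider the fiber product over $B$ of copies of $X$ indexed by $\Theta$. Let $L^\sharp$ and $\Theta$ act on it by $(\ell y)_\theta=\theta(\ell)y_\theta$ and $(\theta'y)_\theta=y_{\theta\theta'}$. Put
\[
X^\sharp=\big\{(\theta(\ell)x)_{\theta\in\Theta}:\ b\in B,\ x\in X_b^E,\ \ell\in L_b^\sharp\big\}.
\]
This is the union of the $L^\sharp$-orbits through the diagonal copy of $X^E$. The stabilizer of $x\in X^E$ is $\bigcap_\theta\theta(N_x\cap L^\sharp)$. It is a lattice in $L^\sharp$, because $\fl^\sharp$ and $\Theta$ are rational. The components of $X_b^E$ are orbits of $\exp\fl_0$, so the fiber of $X^\sharp$ over $b$ is a finite union of compact orbits. In a chart the whole construction is a product. Hence $X^\sharp$ is a closed manifold, and the space $B^\sharp$ of $L^\sharp$-orbits is a finite covering of $B$. By i) we obtain nil bundles.

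Finally, a point of $X^\sharp$ is fixed by $\Theta$ exactly if it is diagonal, that is, if $\theta(\ell)x=\ell x$ for all $\theta$. As $E$ acts on $L^\sharp$ through $\Theta$, this implies $\ell x\in X^E$.
\end{proof}

Let $\Theta_j=\langle\theta_i:i\neq j\rangle$. The third lemma is where the freeness of the $K$-action is decisive. Its argument with a shortest cycle is familiar from the theory of Bott towers, compare \cite{MP}.

\begin{lem}\label{cycle}
Let $b\in B^\sharp$, and let $T_j$ be the fixed set of $\Theta_j$ in $X_b^\sharp$.
\begin{enumerate}
\item If $d\in K_b$ acts on $V_j$ by $-\mathrm{id}$, then $\theta_jd$ has no fixed point in $T_j$.
\item If $b$ is principal, there is a $j$ such that $\theta_jd$ has no fixed point in $T_j$ for any $d\in K_b$ which induces a nontrivial element of $\Omega_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a $\Theta$-fixed point $x\in X_b^\sharp$. Every point of the fiber has the form
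\[
y=\ell_0\exp(v_1)\cdots\exp(v_q)\,x,\qquad \ell_0\in\exp\fl_0,\ v_i\in V_i,
\]
with commuting factors. We have $\theta_iy=y$ if and only if $\exp(2v_i)x=x$. In particular, every $y\in T_j$ equals $\exp(v_j)x'$ for some $\Theta$-fixed point $x'$. In the situation of i) we get $\theta_jdy=\exp(v_j)dx'$. This differs from $y$, since $K$ acts freely.

Suppose that ii) fails. Then for each $j$ there is a $d_j\in K_b$, inducing a nontrivial element of $\Omega_0$, such that $\theta_jd_j$ fixes some $y\in T_j$. Write $y$ as above. For $i\neq j$ the element $\exp(2v_i)$ fixes $x$, and hence also $d_jx$. Therefore
\[
\theta_jd_jy=\ell_0\prod_{i\neq j}\exp(v_i)\cdot\exp(-\chi_j(d_j)v_j)\,d_jx .
\]
Comparing with $y$, we find $d_jx=\exp(w_j)x$ for some $w_j\in V_j$.

Draw an arrow $j\to i$ if $\chi_i(d_j)=-1$. By faithfulness, an arrow starts at every $j$. Let $J$ be the vertex set of a shortest directed cycle, possibly a loop. By minimality, each $i\in J$ receives exactly one arrow from $J$. So $d=\prod_{j\in J}d_j$ acts by $-\mathrm{id}$ on $\bigoplus_{j\in J}V_j$. Moreover $dx=\exp(w)x$ with $w=\sum_{j\in J}\pm w_j$. Thus $d\neq1$ fixes $\exp(w/2)x$, a contradiction.
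\end{proof}

\begin{proof}[Proof of Proposition \ref{induction}]
We use induction on the pair $(\iota,m)$, ordered lexicographically. By Lemma \ref{holonomy} ii), only finitely many pairs occur for given $k$. In case ii) we may therefore let $c$ depend on the pair. We choose
\[
c(k,\rho,\iota,m)\geq(\rho+k)^2+3k,
\]
and at least as large as all $c(k,\rho',\iota',m')$ with $\rho'\leq\rho+2k$ and $(\iota',m')<(\iota,m)$.

In each step below we choose an involution and apply Lemma \ref{fixed}. Every generic piece with a smaller pair is then negligible by induction. In case i) this is clear. In case ii) it holds because the bundles on the piece have total rank at most $\rho+2k$. In case iii) we only use involutions of $F$ itself. Then $m'\leq m$ and $\rho'=\rho+m-m'$, so
\[
\beta+m'-\rho'=\beta+m-\rho-2(m-m')>\tfrac52(\sigma+m').
\]
We may assume $F\neq\emptyset$. By \eqref{index}, we are free to pass to coverings of $B$ of odd degree.

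\smallskip
\emph{Step 1: $E$ acts trivially on $\fl$.} Then $X^E=X$. The intersection $\Lambda_b$ of $N_x$ with the center of $L_b$ is a lattice in the center, independent of $x\in X_b$. After a covering of odd degree, $\frac12\Lambda/\Lambda$ has a nonzero $K$-invariant section. Translation by it is an automorphism $\tau$ of order two, which acts freely on $X$ and trivially on $\fl$.

Consider a generic piece of the fixed set of $\tau$ in $F$. If its type is not in $\Omega$, its index is smaller, by \eqref{index}. If its type is a nontrivial element of $\Omega$, then $m'<m$. If its type is trivial, it is empty. So all generic pieces are negligible, and Proposition \ref{boardman} with $s=\sigma+m$ proves the claim.

\smallskip
From now on let $\fl_0\neq\fl$. After a covering of odd degree we apply Lemma \ref{split}. We treat each component of $B^\sharp/K$ separately, and so assume that $B^\sharp/K$ is connected. Then $F=(X^\sharp)^\Theta/K$. The symbols $\Omega$, $\Omega_0$ and $\iota$ still refer to $X$. Since $G$ acts faithfully on $\fl^\sharp$, \eqref{index} also holds for $X^\sharp$ and its base changes. Fix a principal point $b\in B^\sharp$ and choose $j$ by Lemma \ref{cycle} ii). Recall that a nonempty generic piece has points over $b$.

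\smallskip
\emph{Step 2: cases i) and ii).} Let $P=(X^\sharp)^{\Theta_j}/K$, with the involution $\theta_j$ and the basic bundles $V_j,U_1,\dots,U_p$. The generic piece of trivial type is $F$. Its normal bundle is $V_j$, and over it the involution acts trivially on basic bundles. Consider any other nonempty generic piece, of type $d$.
\begin{itemize}
\item If $d\notin\Omega$, its index is smaller than $\iota$.
\item If $d\in\Omega\setminus\Omega_0$, then $\chi_j(d)=1$ by Lemma \ref{cycle} i). So the subalgebra fixed by $\Theta_j$ and $\theta_jd$ is $\fl_0^{\,d}$, and $m'<m$.
\item The case $1\neq d\in\Omega_0$ is excluded by the choice of $j$.
\end{itemize}
Hence these pieces are negligible. The remaining part $S$ of the fixed set has dimension at most $\sigma+k$. By Lemma \ref{cycle} i), the involution nowhere acts on $V_j|_S$ by $-\mathrm{id}$. Proposition \ref{reflection} proves the claim.

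\smallskip
\emph{Step 3: case iii).} Now the stabilizers in $L^\sharp$ are constant along the fibers of $X^\sharp\to B^\sharp$, and they meet $V_j$ in a bundle of lattices $\Lambda$. After a covering of odd degree, with $b$ replaced by a point above it, $\frac12\Lambda/\Lambda$ has a nonzero invariant section. The corresponding translation $\tau$ commutes with $\Theta$, so it acts on $F$.

As before, generic pieces whose type is not in $\Omega_0$ are negligible, and the piece of trivial type is empty. A nonempty piece of type $1\neq d\in\Omega_0$ would give a $\Theta$-fixed point $x\in X_b^\sharp$ and $w\in V_j$ with $dx=\exp(w)x$. The point $\exp(w/2)x\in T_j$ would be fixed by $d$ if $\chi_j(d)=-1$, and by $\theta_jd$ if $\chi_j(d)=1$. Both are impossible. So Proposition \ref{boardman} applies with $s=\sigma+m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{smooth}]
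By Lemma \ref{frames}, we can apply Proposition \ref{induction} to $X=FM_i$, with $E=1$ and $\rho=0$. Then $F=M_i$, $m=k$, $\beta=n-k$ and $\sigma=\dim\Sing(Y)$. By Thom's theorem, $M_i$ has a nonzero Stiefel--Whitney number. Hence $\sigma\neq-\infty$ and $n-k\leq3\sigma+c(k,0)$. For flat fibers we get $n\leq\frac52(\sigma+k)$. This proves the theorem.

The first claim of the corollary follows from i) by contradiction. If $\eps$ is small, so is the volume of $M$. Then the Pontryagin numbers vanish by Chern--Weil theory, and the second claim follows from \cite{Wal}.
\end{proof}

We close with the examples announced in the introduction.

\begin{ex}\label{sharp}
Let $\mathcal R=\F[a_1,a_2,\dots]$, and let $\varphi=\prod(1+a_1x+a_2x^2+\cdots)$, the product being taken over the roots of a bundle. A closed manifold $M$ bounds exactly if $\langle\varphi(TM),[M]\rangle=0$. For a manifold $P$ with involution, let $J(P)\in\mathcal R[[t]]$ be the equivariant integral of $\varphi(TP)$. It is additive and multiplicative in $P$. If $\tilde W\to W$ is a double covering with class $t\in H^1(W)$, then $M=(P\times\tilde W)/\Z_2$ satisfies
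\[
\langle\varphi(TM),[M]\rangle=\langle\varphi(TW)J(P),[W]\rangle .
\]
We take for $W$ the flat $k$-dimensional real Bott manifold whose cohomology has the relations $y_1^2=0$ and $y_j^2=y_jy_{j-1}$. The class $t=y_k$ satisfies $t^k\neq0$.

Let $A=\{x_0z_0+x_1z_1+x_2z_2=0\}\subset\mathbb{RP}^2\times\mathbb{RP}^4$. This Milnor hypersurface does not bound, so $J(A)$ has a nonzero constant term for any involution. We use the one which changes the signs of $x_2,z_2,z_4$. Its fixed set has dimension $2$. Let $C$ consist of two copies of $\mathbb{CP}^2$, one with complex conjugation and one with the trivial involution. By Example \ref{dold}, $J(C)$ vanishes to order exactly one in $t$. So $J(A^N\times C^k)$ vanishes to order exactly $k$, and $(A^N\times C^k\times\tilde W)/\Z_2$ has a component $M$ which does not bound.

Let $N\geq1$. The dimension of $M$ is $n=5N+5k$. When the flat metric on $W$ is scaled down, $M$ collapses with bounded curvature and diameter, and with flat fibers, to an orbifold $Y=(A^N\times(\mathbb{CP}^2)^k)/\Z_2$ of codimension $k$. Its singular set has dimension at most
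\[
2N+4k=\tfrac{2n}5+2k .
\]
\end{ex}

\end{document}
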